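\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\def\calP{\mathcal{P}}
\def\calF{\mathcal{F}}
\def\Ot{\widetilde{O}}

\begin{document}

\title{Computing $L_1$ Shortest Paths from All Sources\\ among Polygonal Obstacles in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $h$ pairwise disjoint polygonal obstacles with $n$ vertices in total, we build a data structure in $O(n+h^{1+\epsilon})$ time and space, for any constant $\epsilon>0$, that returns the exact $L_1$ geodesic distance between \emph{any two} query points in $O(\log n)$ time. A shortest path can then be reported in constant time per segment. Chen and Wang achieved this query time with near-linear preprocessing when one of the two points is fixed in advance. With both points free, the best previous structure had size $O(n+h^2\log^3h/\log\log h)$. Whenever $h\le n^{1-\gamma}$ for a constant $\gamma>0$, our preprocessing is linear, so all sources together cost asymptotically no more than one. We also obtain an exact distance oracle for undirected planar graphs with $O(n^{1+\epsilon})$ preprocessing and $O(\log n)$ query time.
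\end{abstract}

\section{Introduction}

Let $\calP$ be a set of $h\ge2$ pairwise disjoint polygonal obstacles with $n$ vertices in total, enclosed in a rectangle, and let $\calF$ be the free space in that rectangle. For $s,t\in\calF$, let $d(s,t)$ be the minimum $L_1$ length of an $s$-$t$ path in $\calF$. A shortest path map answers queries for $d(s,t)$ under the hypothesis that $s$ is known during the preprocessing. In this paper we remove that hypothesis.

As in \cite{CW}, we assume that no two obstacle vertices share a coordinate. Our algorithms are deterministic and run on the real RAM.

\subsection{Previous Work}

For a fixed source, Mitchell \cite{Mi} obtained $O(n)$ space and $O(\log n)$ query time with $O(n\log n)$ preprocessing. Chen and Wang \cite{CW} reduced the preprocessing to the time needed to triangulate $\calF$. Chan \cite{Ch} recently showed that this time is $O(n+h\log h)$, so their bound is now optimal for a single source.

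For two query points, the known structures with polylogarithmic query time have quadratic size in the worst case. Chen, Klenk, and Tu \cite{CKT} used $O(n^2\log n)$ space for $O(\log^2n)$ query time. Chen, Inkulu, and Wang \cite{CIW} reached $O(\log n)$ query time with $O(n+h^24^{\sqrt{\log h}}\log h)$ space. The best bound we know of is Wang's \cite{Wa}: $O(\log n)$ query time with $O(n+h^2\log^3h/\log\log h)$ space and $O(n+h^2\log^4h/\log\log h)$ preprocessing time.

For planar graphs the quadratic barrier has been broken by means of Voronoi diagrams \cite{Ca,CDW,GMWW,CGMW}. Long and Pettie \cite{LP} achieve $n^{1+o(1)}$ space with $\log^{2+o(1)}n$ query time, and Mozes and Prigan \cite{MP} construct that oracle in $n^{1+o(1)}$ time. These results do not apply directly here. The sparse graphs that preserve $L_1$ distances \cite{CKV} are not planar, and they can have quadratically many crossings.

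\subsection{Our Results}

\begin{theorem}\label{thm:main}
For any constant $\epsilon>0$, we can preprocess $\calP$ in $O(n+h^{1+\epsilon})$ time and space so that, for any $s,t\in\calF$, the distance $d(s,t)$ can be computed in $O(\log n)$ time. A shortest path can be reported in additional time linear in the number of segments reported.
\end{theorem}

Consecutive reported segments may be collinear. For $h\le n^{1-\gamma}$, Theorem~\ref{thm:main} gives the preprocessing, space, and distance query bounds of \cite{CW} for all sources simultaneously. It is the case $r=h^{\Theta(\epsilon)}$ of the following trade-off.

\begin{theorem}\label{thm:trade}
Let $2\le r\le h$ be an integer and $\kappa=\lceil\log_rh\rceil$. In $O(n+2^{O(\kappa)}h(r\log h)^{O(1)})$ time we can build a structure of size $O(n+h(r\kappa)^{O(1)})$ that computes $d(s,t)$ in $O(\log n+2^{O(\kappa)}\log h)$ time and reports a shortest path in $\kappa^{O(1)}$ time per segment.
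\end{theorem}

Thus, after $O(n+h^{1+o(1)})$ preprocessing, we can have either query time $O(\log n+\log^{1+o(1)}h)$, or space $O(n+h\log^{O(1)}h)$ with query time $O(\log n+h^{o(1)})$. We do not attain $O(n+h\log h)$ preprocessing for all $h$; see Section~\ref{sec:con}.

\subsection{Applications}

Undirected planar graphs are a special case of the objects we work with. For them we obtain $O(\log n)$ query time with $O(n^{1+\epsilon})$ preprocessing time and space. With this much space, the query time of \cite{LP} is $O(\log^2n\log\log n)$, while the $O(\log n)$ query time of \cite{GMWW} uses $O(n^{3/2})$ space. Those oracles also handle directed graphs, and ours does not.

\section{An Overview of Our Approach}

Section~\ref{sec:complex} replaces $\calF$ by a \emph{complex} of rectangles and weighted edges whose size depends only on $h$ and $r$. It uses variants of the corridors of \cite{KMM,CW} and the gateways of \cite{CKV,CKT,CIW}. Section~\ref{sec:sep} applies shortest path separators \cite{Th}. What remains is to minimize $d(s,x)+d(x,t)$ over the points $x$ of one shortest path $Q$.

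The standard solution would store, for each $s$, a Voronoi diagram whose sites lie on $Q$ and are weighted by their distances from $s$. This takes quadratic space, since $Q$ is long. Our main idea is that \emph{different sources can share their diagrams}. Partition $Q$ into intervals, and identify two distance vectors on an interval if they differ by a constant. Section~\ref{sec:vec} shows that the number of distinct vectors, summed over the intervals, is almost linear. The proof adapts the contraction approach \cite{DKPW} to multiple-source shortest paths \cite{Kl}. As our graph has crossings, we use turning angles in place of a planar embedding.

In Section~\ref{sec:query}, each distinct vector stores a few Voronoi vertices, called \emph{pivots}, which narrow a query from $r$ subintervals down to two. Searching with Voronoi vertices is due to \cite{GMWW}, and recursing on two candidates to \cite{LP}. Our test is a comparison of distance vectors and takes constant time for constant $\kappa$.

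Section~\ref{sec:pivot} finds each pivot in a grid of quadratic size that is never built. Searches for Voronoi vertices in explicit planar graphs appear in \cite{BGMPW,MP}. Ours combines a sweep in the spirit of Fortune \cite{Fo} with parametric search \cite{Me}.

Throughout, $O^*$ hides a factor $(r\kappa)^{O(1)}$ and $\Ot$ hides a factor $2^{O(\kappa)}(r\log h)^{O(1)}$. Every complex will have $N=O^*(h)$ nodes, so $\log_rN=O(\kappa)$ and $\log N=O(\log h)$.

\section{Reducing the Free Space to a Complex}\label{sec:complex}

\subsection{Notation and Observations}

A \emph{complex} $K$ is a connected plane graph of bounded degree with positive edge lengths, in which some bounded faces are designated as \emph{rooms}. A room is an axis-parallel rectangle, and the edges on its boundary are segments with their true lengths. The other faces are \emph{holes}, the other edges are \emph{links}, and the vertices are \emph{nodes}. A link is drawn as a polygonal curve and is at least as long as the $L_1$ distance between its ends. We store its length, its first and last directions, and its total turning angle. Paths may follow edges or move horizontally and vertically in rooms.

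A \emph{grid} of $K$ is the plane graph obtained by drawing, inside all rooms, a finite set of horizontal and vertical lines that includes those through the nodes of the rooms. The grid with no further lines is $G(K)$. A \emph{track} is a maximal horizontal or vertical grid path with no link and no interior node. A \emph{flip} replaces two consecutive sides of a grid cell on a path by the other two sides. A \emph{staircase} is an $xy$-monotone path such that every interleaving of its horizontal and vertical steps can be obtained by flips and has no interior node.

\begin{lemma}\label{lem:flip}
Any shortest path in a grid can be flipped into one that is cut by its nodes into links and staircases.
\end{lemma}
\begin{proof}
Among the paths obtainable by flips, take one with the most nodes, and consider a piece that is not a link. At a vertex other than a node, any two perpendicular edges bound a cell. Hence consecutive perpendicular steps of the piece can be exchanged, and by maximality no sequence of exchanges creates a node. If the piece had opposite steps, exchanges would make two such steps consecutive, and the path would not be shortest.
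\end{proof}

Every staircase can be made L-shaped. Hence the distance between two points is the same in all grids containing them.

We next define gateways. Number the vertical lines of $G(K)$ as $1,2,\ldots$ from left to right. A \emph{$j$-line} is one whose number is divisible by $r^j$. For each node, each horizontal track leaving it, and each $j\ge0$, mark the first $r$ points where the track meets $j$-lines. Do the same with the axes exchanged. Let $W=W(K)$ consist of the nodes and the marked points, so that $|W|=O^*(N)$.

Let $x$ be a node or a point of a closed room. From $x$, follow a horizontal track to its first point $x'\ne x$ on a $j$-line. If $x'\in W$, then $x'$ is a \emph{gateway} of $x$. Otherwise, the first points of $W$ above and below $x'$ on its vertical track are gateways. Do this for every $j$ and every horizontal direction at $x$, and again with the axes exchanged, ignoring points that do not exist. The other end of each link at $x$ is a gateway too.

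The path just described from a gateway to $x$ is a \emph{connector} of $x$. There are $O(\kappa)$ of them. After $\Ot(N)$ preprocessing, they are found in $O(\kappa\log N)$ time by axis-parallel ray shooting and binary search.

\begin{lemma}\label{lem:gate}
Any shortest path from a node to another grid vertex $x$ can be flipped, without changing its last edge, into a path that ends with a connector of $x$.
\end{lemma}
\begin{proof}
This is clear if the last edge is a link. Otherwise, by symmetry, let it point east. Apply Lemma~\ref{lem:flip} to the rest of the path, and let $w$ be the last node before $x$. The staircase after $w$ has no westward step, since that step could be moved next to the last edge.

Consider the vertical lines that are strictly left of $x$ and not left of $w$. Let $j$ be largest such that they include a $j$-line, and let $\ell$ be the $j$-line among them nearest to $x$. They include fewer than $r$ $j$-lines. Rearrange the staircase to go horizontally from $w$ to $\ell$, then along $\ell$, and then horizontally towards $x$. Its first point on $\ell$ is in $W$, and its last point of $W$ on $\ell$ is a gateway of $x$.
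\end{proof}

Let $\Gamma$ be the directed graph on $W$ whose arcs are the connectors of the points of $W$. Its in-degrees are $O(\kappa)$. By Lemma~\ref{lem:gate} and induction, it preserves distances from nodes.

\subsection{Replacing the Corridors}

We use two known results. The vertical decomposition of $\calF$ can be computed in $O(n+h\log h)$ time \cite{Ch}. A simple polygon can be preprocessed in linear time for two-point $L_1$ distance queries in logarithmic time, with paths reported in time linear in their size \cite{BW}.

Contracting every maximal vertical segment of $\calF$ gives a graph with maximum degree three and $h$ independent cycles. Repeatedly delete its leaves. Select the remaining vertices of degree three, and one generic point on each of the paths into which they cut the remaining graph. Call the corresponding $O(h)$ vertical segments \emph{posts}. They cut $\calF$ into $O(h)$ simple polygons, the \emph{corridors}. Each corridor meets two distinct posts, in two segments called its \emph{doors}. Write $d_C$ for distance within a corridor $C$.

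\begin{lemma}\label{lem:corr}
Let $e,e'$ be the doors of $C$.
\begin{enumerate}
\item Each $s\in C$ has a \emph{gate} $g\in e$ with $d_C(s,q)=d_C(s,g)+|gq|$ for all $q\in e$.
\item All distances in $C$ between $e$ and $e'$ are realized in the union of the doors with either one rectangle spanning between them or one path.
\end{enumerate}
\end{lemma}
\begin{proof}
Contracting the maximal horizontal segments of $C$ gives a tree $T_y$, with lengths measured by height. Define $T_x$ symmetrically. The length of a path is at least the sum of the distances between its ends in the two trees. The Euclidean shortest path attains this bound: it meets each segment of $C$ in a connected set, so its images in the trees never backtrack.

A door maps to a point of $T_x$ and isometrically to a path of $T_y$. Projection onto that path gives Part 1. If the images of the doors in $T_y$ overlap in more than a point, the corresponding horizontal segments between the doors fill the required rectangle. Otherwise, take a shortest path between the closest points of the doors.
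\end{proof}

A gate is determined by the distances to the ends of its door. The rectangle or path is determined by the gates of the door ends. Let $K_0$ consist of the posts, these rectangles as rooms, and these paths as links. It has $O(h)$ nodes and is built in $O(n+h\log h)$ time. By Lemma~\ref{lem:corr}, it preserves distances between points on posts.

\begin{lemma}\label{lem:red}
After $O(n)+\Ot(h)$ preprocessing, a query in $\calF$ reduces in $O(\log n+\kappa^2\log h)$ time to $O(\kappa^2)$ queries between points of $W(K_0)$.
\end{lemma}
\begin{proof}
Locate the corridors $C\ni s$ and $C'\ni t$ \cite{Ki}. A path avoiding all posts is accounted for by $d_C(s,t)$, when $C=C'$. Otherwise $d(s,t)=d_C(s,g)+d(g,g')+d_{C'}(g',t)$ for one of four pairs of gates $g,g'$.

Consider a shortest $g$-$g'$ path in $K_0$ as in Lemma~\ref{lem:flip}. If it has no node, it lies in one link or can be made L-shaped, and we detect this by ray shooting. If it has a node, Lemma~\ref{lem:gate} reroutes it through a gateway of $g$ and a gateway of $g'$. Here a node also counts as its own gateway, and the gateways of a point inside a link are the ends of the link.
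\end{proof}

\subsection{Normalizing the Complex}

Fix a node $o$ on the outer face, and let $\delta(x)$ be the distance from $o$ to $x$. A path is \emph{outward} if $\delta$ increases along it by its full length. A segment $\overline{ab}$ is a \emph{tent} if $\delta(x)=\min\{\delta(a)+|ax|,\delta(b)+|bx|\}$ for all $x$ on it. Equivalently, at every interior point $\delta$ decreases at unit rate in some direction along the segment. A complex is \emph{normal} if every axis-parallel segment in a closed room is a tent and every room has at most twelve nodes.

\begin{observation}\label{obs:tree}
Under the tent condition, every point of a closed room is reached from a corner by an outward path in that room, and every node other than $o$ is the end of an outward edge.
\end{observation}
\begin{proof}
The first claim follows by using a horizontal tent and then a vertical one. For the second, a shortest path arrives at the node either along an edge or from the interior of a room. In the latter case the node is interior to a side of the room, which is a tent. So $\delta$ decreases along some incident edge in both cases. On a link or a tent, this decrease continues to the other end.
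\end{proof}

\begin{lemma}\label{lem:normal}
\begin{enumerate}
\item A complex with $N$ nodes that satisfies the tent condition can be subdivided into a normal complex with $O(N)$ nodes in $O(N\log N)$ time.
\item In $\Ot(h)$ time we can build a normal complex with $O^*(h)$ nodes that has the same points and distances as $K_0$ and has every point of $W(K_0)$ as a node.
\end{enumerate}
\end{lemma}
\begin{proof}
For Part 1, while a side of a room has at least three interior nodes, split the room by the perpendicular chord through a middle one. Let $j(R)$ count the non-corner nodes of room $R$. The two new rooms have $j\ge1$, their total is at least one less than before, and at most one neighboring room gains a node. Hence $\sum_R\max\{0,j(R)-1\}$ decreases. There are thus $O(N)$ splits, each taking $O(\log N)$ time with balanced trees.

For Part 2, let $U$ be the union of the closed rooms of $K_0$. A \emph{wall} is an edge with a room on exactly one side. A \emph{ray} is the longest outward initial part of a vertical track leaving a node. Rays and vertical walls are \emph{barriers}. The \emph{anchors} are the points of $W(K_0)$, the ends of barriers, and the ends of horizontal tracks leaving nodes. From each anchor, draw horizontal segments in $U$ in both directions up to the first barrier. Together with the walls and rays, these divide $U$ into $O^*(h)$ rectangles, which are the new rooms. The links are unchanged.

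We verify the tent condition. Let $x\in U$ not be a node of $K_0$. By Lemma~\ref{lem:flip}, a shortest path from $o$ to $x$ ends with a staircase from a node $w$ of $K_0$. So $\delta$ decreases horizontally from $x$ unless $x$ is on a ray of $w$. Likewise it decreases vertically unless $x$ is on a horizontal track of $w$.

It follows that every horizontal chord through the interior of a new room is a tent. A vertical side of a new room has no anchor in its interior, so it lies in a single ray or wall, and it is a tent in both cases. By continuity, on the room $[x_0,x_1]\times[y_0,y_1]$ we have
\[
\delta(x,y)=\min\{\delta(x_0,y)+x-x_0,\ \delta(x_1,y)+x_1-x\}.
\]
Hence all its axis-parallel segments are tents. The new graph is connected by Observation~\ref{obs:tree}, and we apply Part 1.

For the construction, run Dijkstra's algorithm on $\Gamma$. We can then evaluate $\delta$ anywhere through gateways. The end of a ray is found by binary search over the horizontal lines of $G(K_0)$, since a vertical track is a tent between consecutive lines. One sweep produces the horizontal segments.
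\end{proof}

\section{Shortest Paths in a Normal Complex}\label{sec:sep}

Sections~\ref{sec:vec}--\ref{sec:pivot} prove the following theorem.

\begin{theorem}\label{thm:via}
Let $K$ be a normal complex with $N$ nodes, and let $Q$ be an outward path from $o$ along edges of $K$. There is a finite set $S\subset Q$ containing the ends of $Q$, its nodes, and all points where a track leaving a node meets $Q$ perpendicularly, with the following property. In $\Ot(N)$ time we can build a structure of size $O^*(N)$ that returns
\[
\min_{x\in S}\ d_K(s,x)+d_K(x,t)
\]
for any nodes $s,t$ in $2^{O(\kappa)}\log h$ time. It reports a corresponding walk in $\kappa^{O(1)}$ time per segment or link.
\end{theorem}

\subsection{The Separator Hierarchy}

Let $K$ be the complex of Lemma~\ref{lem:normal}(2), and let $T$ be a spanning tree of outward edges. Triangulate the holes with \emph{virtual} edges, which paths may not use. The edges outside $T$ form a spanning tree $T^*$ of the dual graph, and $T^*$ has bounded degree.

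A bounded-degree tree with $k$ vertices can be split in linear time into $O(r)$ subtrees of size at most $\lceil k/r\rceil$, each adjacent to $O(1)$ others \cite{Fr}. Applying this recursively to $T^*$ gives a hierarchy of \emph{parts} of depth $O(\kappa)$, whose leaves are single faces.

For a part $R$, let $K_R$ consist of the rooms in $R$, the real edges of the faces in $R$, and the paths of $T$ from $o$ to the nodes of these faces. Suppress all other nodes of degree two, except $o$, creating links. Then $K_R$ has $O(|R|)$ nodes. By Observation~\ref{obs:tree}, $\delta$ is unchanged on $K_R$, so $K_R$ is normal.

Let $e$ be an edge of $T^*$ between two children of $R$. Associate with $e$ the two paths of $T$ from $o$ to the ends of $e$. If $e$ lies on a room, extend them along $e$ to the peak of its tent. A path between nodes that meets the fundamental cycle of $e$ then meets one of these two outward paths. We build Theorem~\ref{thm:via} in $K_R$ for both. For a leaf $R$, we tabulate all distances and shortest paths between the nodes of $K_R$.

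\subsection{Wrapping Things Up}

Assign each node to an incident face. Given nodes $s,t$, consider every part $R$ containing both their faces. If $R$ is a leaf, consult its table. Otherwise let $R'$ be the child containing the face of $s$, and query the $O(1)$ paths associated with the edges between $R'$ and its siblings. Return the smallest value found.

Every value is the length of an $s$-$t$ walk. To see that one is optimal, take a shortest path $\pi$ made of links and L-shapes between nodes. Let $R$ be the deepest part containing the face of $s$ such that all faces touching $\pi$ belong to $R$. Then $\pi$ lies in $K_R$, and the query considers $R$. If $R$ is a leaf we are done.

Otherwise some point of $\pi$ touches both a face of $R'$ and a face of $R\setminus R'$. These faces are separated by the fundamental cycle of an edge from $R'$ to a sibling. Hence $\pi$ meets a queried path $Q$. From a common point, $\pi$ either follows $Q$ to a node or end of $Q$, or leaves $Q$ perpendicularly on a track that ends at a node. So $\pi$ contains a point of $S$, and this query returns $d(s,t)$.

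Each level of the hierarchy uses $O^*(h)$ space and $\Ot(h)$ time, and a query makes $O(\kappa)$ calls to Theorem~\ref{thm:via}. Links are expanded using $T$ and the stored corridor paths. Together with Lemma~\ref{lem:red}, this proves Theorem~\ref{thm:trade}, and hence Theorem~\ref{thm:main}.

\section{Computing the Distance Vectors}\label{sec:vec}

We now fix $K$ and $Q$ as in Theorem~\ref{thm:via}. If $Q=\{o\}$ the answer is $\delta(s)+\delta(t)$, so assume otherwise.

\subsection{Cutting along the Separator}

A track meets $Q$ perpendicularly in at most one point that is not a node. Indeed, between two such points $Q$ would be longer than the track. So there are $O(N)$ such points on tracks leaving nodes, and a sweep finds them. Make these points and the end of $Q$ nodes, and apply Lemma~\ref{lem:normal}(1). Let $S$ consist of the nodes $x_1=o,x_2,\ldots,x_k$ now on $Q$.

Cut the complex along $Q$, starting from the outer face and duplicating all of $Q$ except $x_k$. For ray shooting and angles, we regard the slit as infinitesimally open. Its boundary lies on the outer face and visits copies of $x_1,\ldots,x_k,x_k,\ldots,x_1$.

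Let $M$ exceed twice every distance in the cut complex. Attach new nodes $p_1,\ldots,p_m$, where $m=2k$, to these copies by links of length $M$. We call them \emph{tips}. From now on $G$, $W$, and $\Gamma$ refer to the resulting complex, except that we omit the arcs of $\Gamma$ that enter tips.

The \emph{distance vector} of a vertex $x$ is $f_x(i)=d_G(p_i,x)$. If $x$ is not a tip, then $M\le f_x(i)<3M/2$.

A shortest path in $K$ to a point of $S$ may be assumed to follow $Q$ after first touching it, so it survives the cut. Using any copies of $s$ and $t$, the value required in Theorem~\ref{thm:via} is therefore
\begin{equation}\label{eq:via}
\min_i\big(\min\{f_s(i),f_s(m+1-i)\}+f_t(i)\big)-2M.
\end{equation}

Call a vector $g$ \emph{bitonic} if there are no indices $i,j,k,l$, in this cyclic order, with $\max\{g(i),g(k)\}<\min\{g(j),g(l)\}$. The next lemma is a form of the standard non-crossing property of shortest paths.

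\begin{lemma}\label{lem:bit}
In any connected plane graph with positive lengths that has $p_1,\ldots,p_m$ in this order on one face, $f_x-f_y$ is bitonic for all vertices $x,y$.
\end{lemma}
\begin{proof}
Let $g=f_x-f_y$ and $\psi(v)=d(v,x)-d(v,y)$. By the triangle inequality, $\psi\le g(i)$ on a shortest path from $p_i$ to $x$, and $\psi\ge g(j)$ on a shortest path from $p_j$ to $y$. A violation would therefore give disjoint paths from $p_i$ to $p_k$ and from $p_j$ to $p_l$. This contradicts planarity.
\end{proof}

\subsection{Turning Angles}

Draw a simple curve $\Sigma$ in the outer face that starts just before $p_1$ and visits the tips in order. Reversing the numbering if necessary, we have $G$ on its left and the unbounded region on its right.

For a simple path $P$ from $p_i$, let $\tau(P)$ be the total signed turning angle of $\Sigma$ up to $p_i$ followed by $P$. Such an angle is stored as a direction and an integer number of full turns. For a non-tip $v\in W$, let $\Theta_i(v)$ be the maximum of $\tau$ over shortest paths from $p_i$ to $v$ in $G$. A pair $(e,\theta)$ \emph{leads to $v$ for $i$} if $\Theta_i(v)=\theta$ and some path attaining this maximum ends with the connector $e$.

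\begin{lemma}\label{lem:rot}
Let $v\in W$ not be a tip.
\begin{enumerate}
\item $\Theta_1(v)\le\cdots\le\Theta_m(v)\le\Theta_1(v)+2\pi$.
\item For every $i$, some pair leads to $v$.
\item The indices for which a given pair leads to $v$ form an interval.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $i<j$. Suppose simple paths $P$ from $p_i$ and $P''$ from $p_j$ coincide from their first common vertex $x$ to their end $v$. Their initial parts and $\Sigma$ form a simple counterclockwise curve $Z$, whose total turning is $2\pi$. Comparing the turns at $p_i$ and $x$ gives
\begin{equation}\label{eq:turn}
\tau(P'')-\tau(P)=
\begin{cases}
0&\text{if $v$ is outside $Z$},\\
2\pi&\text{if $v$ is inside $Z$},\\
\text{the interior angle of $Z$ at $v$}&\text{if $v=x$}.
\end{cases}
\end{equation}
The same computation for a grid cell shows that a flip which keeps the last edge also keeps $\tau$. With Lemma~\ref{lem:gate}, this proves Part 2.

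Let $P$ and $P'$ attain $\Theta_i(v)$ and $\Theta_j(v)$. Let $P''$ follow $P'$ until it first meets $P$, and then follow $P$. It is a shortest path, so \eqref{eq:turn} gives $\Theta_j(v)\ge\tau(P'')\ge\Theta_i(v)$. Rerouting $P$ onto $P'$ instead gives $\Theta_i(v)\ge\Theta_j(v)-2\pi$. This proves Part 1.

For Part 3, let $(e,\theta)$ lead to $v$ for $i$ and $j$, and choose $P,P'$ to end with $e$. Then $P''$ ends with $e$ and $\tau(P'')=\theta$, so $v$ is outside $Z$. For $i<l<j$, a shortest path from $p_l$ to $v$ starts into the interior of $Z$. It must therefore meet $P$ or $P''$ on $Z$. Reroute it at the first such vertex. The result is a shortest path ending with $e$. The curve it forms with $P$ or $P''$ is enclosed by $Z$, so its turning is $\theta$ by \eqref{eq:turn}. Finally, $\Theta_l(v)=\theta$ by Part 1.
\end{proof}

\subsection{Sharing the Vectors}

Build a balanced tree of intervals on $[1,m]$ with degree at most $r$ and depth $O(\kappa)$. The children of an interval partition it, and the leaves are single indices.

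\begin{lemma}\label{lem:share}
In $\Ot(N)$ time we can compute sets $V_I\subseteq W$ for all tree intervals $I$, with $V_{[1,m]}=W$, $V_{\{i\}}=\{p_i\}$, and $\sum_I|V_I|=O^*(N)$. For each child $I'$ of $I$ and each non-tip $v\in V_I$, we also obtain a \emph{representative} $v'\in V_{I'}$ and a number $c$ with $f_v=f_{v'}+c$ on $I'$. The representative is a tip only if $I'$ is a leaf.
\end{lemma}
\begin{proof}
Call a non-tip $v$ \emph{settled} on $I$ if one pair $(e,\theta)$ leads to $v$ for both the first and the last index of $I$. By Lemma~\ref{lem:rot}, the pair then leads to $v$ throughout $I$. Thus $\Theta_i(v)$ is constant on $I$, and $f_v=f_u+|e|$ on $I$, where $u$ is the tail of $e$.

For $I$ other than the root, let $V_I$ consist of the tips indexed by $I$ and the unsettled non-tips. Following the arcs $e$ backwards from a settled vertex decreases the distance, and so reaches a representative in $V_I$. An arc from $p_i$ lies on no shortest path from another tip, which gives the last claim.

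By Lemma~\ref{lem:rot}(1) and bounded degree, $\Theta_i(v)$ takes $O(1)$ values. Hence only $O(\kappa)$ pairs ever lead to $v$. If $v$ is unsettled on $I$, the interval of one of these pairs ends in $I$. So $v$ is unsettled on $O(\kappa)$ intervals of each level, which proves the size bound.

We compute the sets from the top down. For each $I$ we keep a graph $\Gamma_I$ on $V_I$, starting with $\Gamma$ at the root. Each arc $(u,v)$ of $\Gamma$ with $v\in V_I$ appears in $\Gamma_I$ with $u$ replaced by its representative and the offset added to its length. If $u$ is settled, the arc also stores the constant $\Theta_i(u)$. Arcs from tips outside $I$ are dropped. The graph has $O(\kappa|V_I|)$ arcs and preserves distances from $p_i$ for $i\in I$.

Dijkstra's algorithm in $\Gamma_I$ identifies the arcs on shortest paths from $p_i$. For such an arc $e$, the turning of $P$ followed by $e$ is a nondecreasing function of $\tau(P)$. Processing the vertices in order of distance therefore gives all values $\Theta_i$ and all leading pairs. We do this for the first and last index of each child $I'$. This determines $V_{I'}\subseteq V_I$, the representatives, and $\Gamma_{I'}$.
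\end{proof}

\subsection{Comparing the Vectors}

A vector is \emph{spliced} if it consists of $\kappa^{O(1)}$ consecutive pieces, each of the form $f_v+c$ for a non-tip $v\in W$. The vector of a tip is spliced, with at most three pieces. A vector $g$ \emph{dips} on $[a,b]$ if $g(i)<\min\{g(a),g(b)\}$ for some $a<i<b$.

\begin{lemma}\label{lem:dip}
With $\Ot(N)$ further time and $O^*(N)$ space, the following holds. Let $g$ be a bitonic difference of two spliced vectors. In $\kappa^{O(1)}$ time we can evaluate either vector at an index and decide whether $g$ dips on a given range. The set $\{i:g(i)\le0\}$ is a cyclic interval and can be found in $\kappa^{O(1)}\log N$ time.
\end{lemma}
\begin{proof}
We evaluate $f_v(i)$ by adding offsets down the tree.

For every $I$, every run of consecutive children of $I$, and both directions, rank the non-tips of $V_I$ lexicographically by the sequence of increments of their vectors over the run. The ranks are computed from the bottom up, by sorting tuples made of ranks in the children and increments between children. Any range splits into $O(\kappa)$ runs. Treating the pieces separately, we can thus decide in $\kappa^{O(1)}$ time whether $g$ is constant on a range and, if not, find the sign of its first change from either end.

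By symmetry let $g(a)\le g(b)$. We claim that $g$ dips on $[a,b]$ exactly when its first change from $a$ is a decrease, or $g(a)=g(b)$ and its first change from $b$ is a decrease. Sufficiency is clear. Conversely, suppose $g$ dips at $i$, and its first change from $a$ is an increase, at $i'<i$. The indices $a,i',i,b$ violate bitonicity unless $g(a)=g(b)$. In that case, an increase from $b$, at $i''>i$, would give the violation $a,i',i,i''$.

A bitonic vector cannot dip on both halves of a range. So we find a minimum of $g$ by binary search, recording the values at the ends of the ranges visited. We find a maximum in the same way from $-g$. Bitonicity makes $g$ monotone on both arcs between these two indices, and two more binary searches give $\{i:g(i)\le0\}$.
\end{proof}

\section{Answering Queries through a Separator}\label{sec:query}

\subsection{Pivots}

Let $J\subseteq[1,m]$ carry weights $\omega(i)\in[M,3M/2)$. Let $A<B<C$ be intervals that partition $[1,m]$ and each meet $J$. Put $\omega(i)=2M$ for $i\notin J$, and define
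\[
D(x)=\min_i\ \omega(i)+f_x(i).
\]
An index attaining the minimum is \emph{optimal} for $x$. If $x$ is not a tip, its optimal indices lie in $J$, since indices in $J$ give less than $3M$ and the others give at least $3M$. The only optimal index for $p_i$ is $i$.

A \emph{pivot} consists of indices $a\in A$, $b\in B$, $c\in C$ and a spliced vector $\varphi$ such that
\begin{enumerate}
\item $\omega+\varphi\ge0$, with equality at $a$, $b$, and $c$; and
\item $f_t-\varphi$ is bitonic for every $t\in W$.
\end{enumerate}

\begin{lemma}\label{lem:elim}
Given a pivot and a non-tip $t\in W$, in $\kappa^{O(1)}$ time we can name $X\in\{A,B,C\}$ such that $(J\setminus X)\cup(J\cap\{a,b,c\})$ contains an optimal index for $t$.
\end{lemma}
\begin{proof}
Let $g=f_t-\varphi$. Then $\omega+f_t\ge g$, with equality at $a,b,c$. It suffices to find $X$ on which $g\ge\min\{g(a),g(b),g(c)\}$. Indeed, if such an $X$ contains an optimal index, then one of $a,b,c$ is optimal too, and hence lies in $J$.

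If $g$ dips on $[a,b]$, bitonicity gives $g\ge\min\{g(a),g(b)\}$ outside $[a,b]$, and we take $X=C$. If it dips on $[b,c]$, we likewise take $X=A$. If it dips on neither, the inequality holds on $[a,c]$, and we take $X=B$.
\end{proof}

The next lemma is proved in Section~\ref{sec:pivot}.

\begin{lemma}\label{lem:pivot}
Suppose a procedure returns, for any non-tip $t\in W$, the minimum of $\omega+f_t$ and a minimizing index on each of $J\cap A$, $J\cap B$, and $J\cap C$. After $\Ot(N)$ preprocessing that is independent of $\omega,J,A,B,C$, a pivot can be computed with $(\kappa\log N)^{O(1)}$ calls and additional time.
\end{lemma}

\subsection{The Main Algorithm}

For every non-leaf interval $I$ and non-tip $v\in V_I$, we build a structure that returns $\min_{i\in I}f_v(i)+f_t(i)$ and a minimizing index.

The structure is a decision tree whose states are lists of children of $I$, starting with all of them. A list of $k\ge3$ children is split into three consecutive sublists of size at least $\lfloor k/3\rfloor$. Let $J$ be the union of the listed children, and let $\omega=f_v$ on $J$. Choose $A,B,C$ to contain one sublist each, and store a pivot. The three successor states each omit one sublist. In every step $k-2$ shrinks by a factor of at least $3/2$. Hence the decision tree has depth at most $1+\log_{3/2}r$ and size $O(r^3)$.

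A query follows Lemma~\ref{lem:elim} down the decision tree, recording the values at the indices in $J\cap\{a,b,c\}$. It then recurses on the at most two remaining children, using the representatives and offsets of $v$, and returns the best value seen. Leaves are evaluated directly. Correctness follows from Lemma~\ref{lem:elim}. The recursion visits $2^{O(\kappa)}$ intervals and spends $\kappa^{O(1)}\log r$ time in each.

By Lemma~\ref{lem:share}, there are $O^*(N)$ pivots in all. We build the structures from the bottom up. The procedure required by Lemma~\ref{lem:pivot} then consists of at most $r$ queries to structures that already exist. So the total construction time is $\Ot(N)$.

We build a second copy for the reversed weights $i\mapsto f_v(m+1-i)$ on the mirrored intervals. Two queries at the root now evaluate \eqref{eq:via}. To report the walk, trace back from $s$ and from $t$ in $\Gamma$, testing the $O(\kappa)$ incoming arcs at each step against the distances from the appropriate tip. This proves Theorem~\ref{thm:via}, given Lemma~\ref{lem:pivot}.

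\section{Computing a Pivot}\label{sec:pivot}

\subsection{Preliminaries and Preprocessing}

Every non-tip vertex of $G$ keeps the value of $\delta$ that it had before the cut. By Observation~\ref{obs:tree}, it is reached by an outward path from one of the two copies of $o$.

Add a vertex $\rho$ and join it by virtual edges to both copies of $o$. Add the virtual cycle $\rho p_1\cdots p_m\rho$, and regard the face it bounds as the outer face. Next to each room edge that borders a hole, draw a parallel virtual edge in the hole, creating a \emph{thin} face. Triangulate the remaining inner holes. This gives an explicit plane graph $H^+$ of size $O(N)$ whose inner faces have bounded size.

Let $G^+$ be obtained from $H^+$ by drawing the grid, one diagonal in each cell, and a fan in each thin face. Its inner faces have at most three sides, and none has three tips. We do not construct $G^+$. Virtual edges have no effect on distances.

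Form a spanning tree of $H^+$ from the path $\rho p_1\cdots p_m$, the edges from $\rho$ to the copies of $o$, and one outward edge into each other node. The dual spanning tree has bounded degree, and the outer face is a leaf of it. We compute a decomposition of the dual tree by centroid edges, and prepare the primal tree for binary search along root paths.

\subsection{Observations}

\emph{Color} each vertex by the first of $A,B,C$ that contains an optimal index for it, and color $\rho$ by $A$. The \emph{level} of a non-tip vertex $x$ of $G$ is the pair $\ell(x)=(D(x)-\delta(x),\,\text{color of }x)$, ordered lexicographically. This tie-breaking amounts to adding infinitesimals $0,\eta,2\eta$ to the weights in $A,B,C$. Tips have level $-\infty$, and $\rho$ has level $+\infty$. Through its gateways, the color, level, and an optimal index of a vertex are found with $O(\kappa)$ calls to the given procedure.

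The triangle inequality for the perturbed weights gives two facts:
\begin{itemize}
\item[(i)] Levels do not increase along an outward path.
\item[(ii)] If $i$ is an optimal index for $x$ in the color of $x$, then every vertex of a shortest path from $p_i$ to $x$ has the color of $x$ and level at most $\ell(x)$.
\end{itemize}

\begin{observation}\label{obs:sp}
If the vertices of $G^+$ are partitioned into three connected classes, each occupying one nonempty arc of the outer cycle, then exactly one inner face meets all three.
\end{observation}
\begin{proof}
Such a face exists by Sperner's lemma. Two such faces and the outer face, together with the three classes, would give a planar drawing of $K_{3,3}$.
\end{proof}

By (ii) the color classes are connected, so there is a unique face $F$ with colors $A,B,C$.

A \emph{cap} is a set $O$ of the form $\{\ell>\lambda\}$ or $\{\ell\ge\lambda\}$ that contains $\rho$ and no tip. Given a cap, recolor its vertices with a fourth color, also called $O$. The class $O$ is connected by (i), and the other three remain connected by (ii). Thus, for $X\in\{A,C\}$, exactly one inner face has the colors $O$, $X$, and a third color. Call it $F(O,X)$.

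\begin{lemma}\label{lem:decide}
A cap $O$ contains no vertex of $F$ if and only if the third color of $F(O,A)$ is $C$.
\end{lemma}
\begin{proof}
Apply Observation~\ref{obs:sp} twice after recoloring. With classes $O$, $A$, $B\cup C$, exactly one face has type $OAB$ or $OAC$. With classes $A$, $B$, $C\cup O$, exactly one face has type $OAB$ or $ABC$. Hence a face of type $OAC$ exists exactly when a face of type $ABC$ remains. The latter can only be $F$.
\end{proof}

\subsection{The Search}

\begin{lemma}\label{lem:find}
$F(O,X)$ can be found by determining the color, and membership in $O$, of $O(\log^2N)$ vertices.
\end{lemma}
\begin{proof}
The \emph{parity} of a path is the number, modulo two, of its edges with one end colored $O$ and the other $X$. Among the inner faces of $G^+$, only $F(O,X)$ has a boundary of odd parity. So a cycle encloses this face exactly when its parity is odd.

By (i), the vertices of $O$ form a prefix of any outward path. The parity of the path is thus determined by one binary search for the end of this prefix. The same holds for a root path of our spanning tree. An axis-parallel grid path in a closed room is a tent, so it consists of two outward paths and at most one more edge. All these parities therefore cost $O(\log N)$ tests each.

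The fundamental cycle of an edge of $H^+$ consists of two root paths and that edge. By testing $O(\log N)$ centroid edges, we find the face of $H^+$ containing $F(O,X)$. If it is a room, we bisect it repeatedly by grid lines, testing the boundaries of the resulting rectangles, until one cell remains. If it is thin, we bisect its fan in the same way.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pivot}]
Let $\lambda^*$ be the highest level of a vertex of $F$. We have $\lambda^*>-\infty$, because $F$ does not consist of three tips. Only one vertex of $F$ attains $\lambda^*$, because the colors of its vertices differ. So $O^*=\{\ell\ge\lambda^*\}$ is a cap containing exactly one vertex of $F$. Consequently $F$ is $F(O^*,A)$ or $F(O^*,C)$.

We run Lemma~\ref{lem:find} for both faces without knowing $\lambda^*$. Membership in $O^*$ is known for $\rho$ and the tips. Any other vertex $x$ lies in $O^*$ exactly when the cap $\{\ell>\ell(x)\}$ contains no vertex of $F$. We decide this by Lemmas~\ref{lem:decide} and~\ref{lem:find}. We thus find $F$ after evaluating $O(\log^4N)$ vertices.

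Let $y_A,y_B,y_C$ be the vertices of $F$. If $y_A=\rho$, contract the virtual edge $\rho p_1$ and take $y_A=p_1$. Let $a\in A$, $b\in B$, $c\in C$ be optimal indices for these three vertices, and put
\[
\varphi(i)=\min_{X\in\{A,B,C\}}\ f_{y_X}(i)-D(y_X).
\]
The first property of a pivot follows from the definition of $D$.

For the second, insert a vertex $z$ in $F$ and join it to each $y_X$ by an edge of length $L-D(y_X)$. For large $L$, this changes no existing distance, and $f_z=\varphi+L$. The graph is still plane, with the tips in order on one face. So $f_t-\varphi$ is bitonic by Lemma~\ref{lem:bit}.

It remains to write $\varphi$ as a spliced vector. By Lemma~\ref{lem:gate}, it is the minimum of $O(\kappa)$ vectors $f_w+\text{const}$ with $w\in W$. By Lemmas~\ref{lem:bit} and~\ref{lem:dip}, we can find the cyclic interval on which any one of them is at most any other. The $O(\kappa^2)$ ends of these intervals cut $[1,m]$ into ranges, on each of which a single vector is smallest.
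\end{proof}

\section{An Application to Planar Graphs}

\begin{corollary}
For any constant $\epsilon>0$, an undirected planar graph with $n$ vertices and nonnegative edge lengths can be preprocessed in $O(n^{1+\epsilon})$ time and space so that exact distances can be computed in $O(\log n)$ time.
\end{corollary}
\begin{proof}
Treat each component separately. Split vertices to make the degrees at most three, and give the new edges and all zero-length edges a symbolic infinitesimal length. A straight-line drawing of the result is a normal complex with no rooms, except that a link may be shorter than the $L_1$ distance between its ends. That condition was used only to count intersections of $Q$ with tracks, and here there are no tracks. Apply Section~\ref{sec:sep} with $n$ in place of $h$ and $r=n^{\Theta(\epsilon)}$.
\end{proof}

\section{Conclusions}\label{sec:con}

Exact $L_1$ shortest path queries in logarithmic time require neither a fixed source nor quadratic space. For $h\le n^{1-\gamma}$, our preprocessing time and space are linear and hence optimal.

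When $h$ is close to $n$, our bounds exceed the single-source bounds of \cite{CW,Ch} by a factor of up to $h^\epsilon$. We do not know whether $O(n+h\log h)$ preprocessing suffices for $O(\log n)$ query time. The main loss comes from keeping two children at each level of the query, which forces either a large degree $r$ or a large factor $2^{O(\kappa)}$. Even for planar graphs, it is open whether space $n\log^{O(1)}n$ can be combined with polylogarithmic query time \cite{LP}.

\end{document}
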